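\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\cP{\mathbb{CP}}
\newcommand\rP{\mathbb{RP}}
\newcommand\C{\mathcal C}
\newcommand\D{\mathcal D}
\newcommand\CN{\mathcal N}
\newcommand\Pol{\mathcal P}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\eps{\varepsilon}
\newcommand\tI{\tilde I}
\newcommand\tR{\tilde R}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On quantitative total reality of meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


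\begin{abstract}
Given a meromorphic function of any degree on a real algebraic curve of any
genus, and a real arc, let $\Om$ be the sum of the harmonic measures of the
arc at the critical points. We show that if $\Om<1$, then the image of the
arc lies in a circular lens of angle $\pi\Om$ with vertices at its ends. We
prove a similar estimate for curves in $\cP^n$ and show that, whatever the
value of $\Om$, the arc meets a hyperplane at most $n+\Om$ times. All these
bounds are sharp. Total reality is the case $\Om=0$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\C$ be a compact Riemann surface of genus $g$, and let
$\gamma:\C\to\cP^n$, $n\ge1$, be a holomorphic map of degree $d$. We always
assume that $\gamma$ is \emph{nondegenerate}, i.e., its image lies in no
hyperplane. The zeros of the Wronskians of local lifts of $\gamma$ to
$\CC^{n+1}\setminus0$ are the \emph{flattening points} of $\gamma$. They form
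a divisor $R$ of degree
$$
N=(n+1)\bigl(d+n(g-1)\bigr).
$$
For $n=1$ these are the $2d+2g-2$ critical points of a meromorphic function.
Points of divisors are always counted with multiplicities.

B.~and M.~Shapiro conjectured that a rational curve with only real flattening
points is projectively equivalent to a real one. This was proved by
A.~Eremenko and A.~Gabrielov~\cite{EG} for $n=1$ and by E.~Mukhin, V.~Tarasov,
and A.~Varchenko~\cite{MTV1} in general. A version in which critical points
are replaced by separated sets of real points with equal values is due
to~\cite{EGSV}. More recently, S.~Karp and K.~Purbhoo~\cite{KP} found a
formula for the Pl\"ucker coordinates of a space of polynomials with a given
Wronskian. They deduced that, if all flattening points of a rational curve are
real, then a real arc free of them meets each hyperplane at most $n$ times.

\medskip
\noindent{\bf Definition.} A \emph{real curve} is a pair $(\C,\si)$, where
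$\si$ is an antiholomorphic involution of $\C$. Its fixed points are called
\emph{real}. We assume throughout that the set $\C_\si$ of real points is
nonempty. The map $\gamma$ is \emph{real} if
$\gamma(\si p)=\overline{\gamma(p)}$ for all $p$. An \emph{arc} is a subset of
$\C_\si$ homeomorphic to $[0,1]$.

\medskip
The total reality problem of~\cite{ESS} asks whether a meromorphic function on
$(\C,\si)$ with only real critical points can be made real by a M\"obius
transformation. The same question for $n>1$ is raised in~\cite[\S4]{DEISS}.
For functions with simple critical points and distinct critical values, the
answer was shown to be positive for $d\le3$ in~\cite{ESS} and for $d=4$ by
A.~Degtyarev, T.~Ekedahl, I.~Itenberg, B.~Shapiro, and
M.~Shapiro~\cite{DEISS}. Degtyarev~\cite{De} settled the range
$g>\frac14d^2+O(d)$, and B.~Shapiro~\cite{Sh} lowered $\frac14$ to $\frac19$
under an assumption on the singularities of an associated curve.

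These theorems say nothing about a function with a single critical point
slightly off $\C_\si$. Here we drop the assumption that the critical points
are real.

\medskip
\noindent{\bf Main Problem.} Estimate how far an \emph{arbitrary} map
$\gamma:(\C,\si)\to\cP^n$ is from a real one in terms of the position of its
flattening points.

\medskip
\noindent{\bf Definition.} Let $I$ be an arc. Its \emph{harmonic measure}
$\om(\,\cdot\,,I)$ is the bounded harmonic function on $\C\setminus\C_\si$
with boundary values $1$ in the interior of $I$ and $0$ on
$\C_\si\setminus I$. We extend it by $1$ to $I$ and by $0$ to
$\C_\si\setminus I$; the result is upper semicontinuous on $\C$. Put
$$
\Om(I)=\Om_\gamma(I)=\sum_{p\in R}\om(p,I).
$$

If $\C=\cP^1$ and $I\subset\RR$, then $\pi\om(p,I)$ is the angle at which $I$
is seen from $p$. In general, a flattening point which stays away from $I$
contributes an amount of the order of at most its distance to $\C_\si$. For
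meromorphic functions our main result is as follows.

\begin{theorem}\label{th:lens}
Let $f$ be a nonconstant meromorphic function on a real curve, and let $I$ be
an arc with ends $a,b$ and $\Om(I)<1$. Then $f$ is injective on $I$, and there
is a M\"obius transformation $\varphi$ such that $\varphi(f(a))=0$,
$\varphi(f(b))=\infty$, and
$$
|\arg\varphi(f(x))|\le\frac\pi2\,\Om(I)
\qquad\text{for all }x\in I\setminus\{a,b\}.
$$
\end{theorem}

To state the result for all $n$, notice that an arc with $\Om(I)<1$ contains
no flattening points. Choose a regular analytic parameter $t$ on $I$ and a
lift $\hat\gamma(t)\in\CC^{n+1}$ of $\gamma|_I$ with Wronskian identically
$1$, and put
$$
\Delta(t_0,\dots,t_n)=\det\bigl(\hat\gamma(t_0),\dots,\hat\gamma(t_n)\bigr),
\qquad t_0<\dots<t_n.
$$
The lift is unique up to an $(n+1)$-st root of unity, which does not affect
$\Delta$. A change of the parameter multiplies the Wronskian by the
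$\binom{n+1}2$-th power of its derivative, and reversing the order of the
points multiplies the determinant by $(-1)^{\binom{n+1}2}$. Hence, up to a
positive factor, $\Delta$ depends only on the $n+1$ points of $I$ and on the
projective equivalence class of $\gamma$.

\begin{theorem}\label{th:angle}
Let $\gamma:(\C,\si)\to\cP^n$ be nondegenerate, and let $I$ be an arc with
$\Om(I)<1$. Then for all $t_0<\dots<t_n$ one has
$\Delta(t_0,\dots,t_n)\ne0$ and
$$
|\arg\Delta(t_0,\dots,t_n)|\le\frac{n}{n+1}\,\pi\,\Om(I).
$$
\end{theorem}

For $\Om(I)\ge1$ the determinants can vanish. The next statement, a Rolle type
theorem, controls this degeneration for all values of $\Om(I)$.

\begin{theorem}\label{th:rolle}
Let $\gamma:(\C,\si)\to\cP^n$ be nondegenerate. For any arc $I$ and any
complex hyperplane $H$, the divisor $\gamma^*H$ has at most $n+\Om(I)$ points
on $I$.
\end{theorem}

These estimates involve neither $g$ nor $d$, and none of them can be improved.

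\begin{proposition}\label{prop:sharp}
Fix a real curve and $n\ge1$. The constants $\frac\pi2$ and $\frac{n\pi}{n+1}$
in Theorems~\ref{th:lens} and~\ref{th:angle} cannot be decreased, even if
$\Om(I)$ is confined to a given open subinterval of $(0,1)$. For any integer
$k\ge1$ and any $\eps>0$ there are $\gamma$, $I$, and $H$ such that
$\gamma^*H$ has $n+k$ distinct points on $I$ and $\Om(I)<k+\eps$. In
particular, the bound $1$ in the assumption $\Om(I)<1$ cannot be increased.
\end{proposition}

The extreme cases of the estimates answer the qualitative questions
of~\cite{ESS} and~\cite[\S4]{DEISS}.

\begin{corollary}\label{cor:real}\

\begin{enumerate}
\item If all flattening points of $\gamma$ are real, then $\gamma$ is
projectively equivalent to a real map.
\item Let $I_j$ be finitely many disjoint arcs and $H_j$ hyperplanes such that
$\gamma^*H_j$ has at least $n+k_j$ points on $I_j$, where $\sum k_j=N$. Then
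$I_j$ contains exactly $k_j$ flattening points, so that {\rm(1)} applies.
\end{enumerate}
\end{corollary}

For $g=0$, Theorem~\ref{th:angle} is a short deduction from the formula
of~\cite{KP}. Estimates for Wronskians with complex zeros were earlier derived
from this formula by Eremenko and T.~Zhang~\cite{EZ}. For the polynomial
curves $(1:x:\dots:x^{n-1}:P(x))$, Theorem~\ref{th:rolle} follows from
M.~Voorhoeve's complex Rolle theorem~\cite{Vo}. We pass to positive genus by
approximating the lift of $\gamma$ to a Schottky covering by rational curves,
without increasing $\Om(I)$ in the limit.

\medskip
The note is organized as follows. In \S\ref{sc:pr} we construct this
approximation and reduce all the statements above to the rational case of
Theorem~\ref{th:rolle}. That case is proved in \S\ref{sc:wr}. Some remarks and
open problems are collected in \S\ref{sc:rmk}.

\section{Proofs}\label{sc:pr}

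The line $\cP^1$ always carries its standard real structure. We begin with the
approximation.

\begin{proposition}\label{prop:approx}
Let $g\ge1$, let $I$ be an arc, and let $A$ be an effective divisor supported
on $I$. There is a holomorphic coordinate $z$ near $I$ identifying $I$ with a
segment $\tI\subset\RR$, an affine chart of $\cP^n$ in which $\gamma$ is a
holomorphic vector function $F(z)$ near $\tI$, and a sequence of rational
vector functions $F_M$ such that
\begin{enumerate}
\item $F_M\to F$ uniformly in a neighborhood of $\tI$, and $F_M-F$ vanishes on
$A$;
\item the rational curves $\gamma_M=(1:F_M)$ are nondegenerate and
$$\limsup_{M\to\infty}\Om_{\gamma_M}(\tI)\le\Om_\gamma(I).$$
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: uniformization.} The interior of the bordered surface $\C/\si$
has a complete conformal hyperbolic metric, all ends being funnels. Thus it is
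the quotient of the hyperbolic plane by a finitely generated free group
$\Gamma\subset PGL_2(\RR)$ of the second kind without parabolic elements. Let
$\Gamma$ act on $\cP^1$ by M\"obius transformations; the elements of negative
determinant interchange the two half-planes. Let $\Lambda\subset\rP^1$ be the
limit set and $\D=\cP^1\setminus\Lambda$. Then $\D/\Gamma$ is the complex
double of $\C/\si$, which is $\C$, see~\cite{AG}. We obtain the real Schottky
covering $\varpi:\D\to\C$. It is an unramified Galois covering with group
$\Gamma$, and
$$
\varpi(\bar z)=\si\varpi(z),\qquad \varpi^{-1}(\C_\si)=\D\cap\rP^1.
$$
Let $\tI$ be a lift of $I$. After a real M\"obius transformation,
$\infty\in\D\setminus\tI$.

For $h\in\Gamma$ let $\|h\|$ be the operator norm of its matrix of determinant
$\pm1$. The spherical derivative of $h$ is at least $\|h\|^{-2}$ everywhere,
and it is $O(\|h\|^{-2})$ on each compact subset of $\D$. By A.~Beardon's
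theorem~\cite{Be}, for a finitely generated Fuchsian group of the second kind
the Poincar\'e series converges with some exponent less than $1$, and the
limit set has zero length. (For cyclic groups this is obvious.) Applying this
to $\Gamma\cap PSL_2(\RR)$, we see that $\Lambda$ has zero length and
\begin{equation}\label{eq:beardon}
\sum_{h\in\Gamma}\|h\|^{-2}\bigl(1+\log\|h\|\bigr)<\infty.
\end{equation}

Put $\tR=\varpi^*R$. For $z\in\D$ one has
$$
\sum_{h\in\Gamma}\om(hz,\tI)=\sum_{h\in\Gamma}\om(z,h^{-1}\tI)
=\om(\varpi(z),I).
$$
Indeed, this is clear for real $z$, and in each half-plane the last two
expressions are bounded harmonic functions with the same boundary values
almost everywhere. Hence
\begin{equation}\label{eq:lift}
\sum_{p\in\tR}\om(p,\tI)=\Om_\gamma(I).
\end{equation}

\smallskip
\emph{Step 2: the functions $F_M$.} Choose the hyperplane at infinity so that
its pull-back to $\C$ is reduced and has no real points, and write
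$\gamma\circ\varpi=(1:F)$. The poles $q_1,q_2,\dots$ of $F$ are simple and
nonreal. They form a bounded set $Q$, which is a finite union of
$\Gamma$-orbits. Let $c_m\in\CC^n\setminus0$ be the residue at $q_m$. Passing
from a pole $q$ to $hq$ multiplies the residue by $h'(q)$ and $|\im q|$ by
$|h'(q)|$. Therefore $\sum|c_m|$ and $\sum|\im q_m|$ converge.

Let $\Pi\subset\D$ be a compact fundamental polygon whose boundary is
piecewise smooth and avoids $Q$. Apply Cauchy's formula to the union of the
$h(\Pi)$ over a large finite set $B\subset\Gamma$. The boundary of this union
is contained in $\bigcup_{h\notin B}h(\partial\Pi)$. As $B$ exhausts $\Gamma$,
this set approaches $\Lambda$, its length tends to $0$, and $F$ is uniformly
bounded on it. Hence
$$
F(z)=F(\infty)+\sum_{m}\frac{c_m}{z-q_m}
$$
locally uniformly in $\D\setminus Q$. Linear combinations of the first
$\deg A$ functions $1/(z-q_m)$ solve any interpolation problem on $A$
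uniquely. So, for large $M$, we can choose
$$
F_M(z)=F(\infty)+\sum_{m\le M}\frac{c_{m,M}}{z-q_m}
$$
such that $F_M-F$ vanishes on $A$, where $c_{m,M}=c_m$ for $m>\deg A$ and
$c_{m,M}\to c_m$ for $m\le\deg A$. This gives~(1).

Let $W$ and $W_M$ be the Wronskians of $(1,F)$ and $(1,F_M)$. Since
$W_M\to W\not\equiv0$, the curve $\gamma_M$ is nondegenerate for large $M$.
Let $R_M$ be its flattening divisor. Away from $\infty$ one has
$$
\tR=\dv W+(n+1)\sum_m q_m,\qquad R_M=\dv W_M+(n+1)\sum_{m\le M}q_m.
$$
By Hurwitz's theorem, applied near $q_m$ to $(z-q_m)^{n+1}W_M$, the divisors
$R_M$ converge to $\tR$ locally in $\D\setminus\infty$. It remains to control
the points of $R_M$ which escape to $\Lambda\cup\infty$.

\smallskip
\emph{Step 3: Jensen's formula for $W$.} For nonreal $\zeta$ let $\om_\zeta$
be the harmonic measure on $\rP^1$ at $\zeta$. Put
$G(\zeta,p)=\log|(\zeta-\bar p)/(\zeta-p)|$ if $p$ lies in the same open
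half-plane as $\zeta$, and $G(\zeta,p)=0$ otherwise. We claim that
\begin{equation}\label{eq:jensen}
\sum_{p\in\tR}G(\zeta,p)=\int\log|W|\,d\om_\zeta-\log|W(\zeta)|
+(n+1)\sum_mG(\zeta,q_m).
\end{equation}
Both sums converge by~\eqref{eq:beardon}. Since $F\circ h=F$, one has
\begin{equation}\label{eq:weight}
W(hz)\,h'(z)^\kappa=W(z),\qquad\kappa=\tbinom{n+1}2.
\end{equation}
The function $\log\bigl(|W(x)|(1+x^2)^\kappa\bigr)$ is integrable on
$\Pi\cap\rP^1$ with respect to the spherical length, as it has only finitely
many logarithmic singularities there. By~\eqref{eq:weight}, it changes by
$O(1+\log\|h\|)$ when $x\in\Pi$ is replaced by $hx$. So~\eqref{eq:beardon}
shows that $\log|W|$ is integrable on $\rP^1$.

The difference $u(\zeta)$ of the two sides of~\eqref{eq:jensen} is harmonic in
both half-planes. For real $x$, the function $\log|\zeta-x|$ is the Poisson
integral of its boundary values, and hence so is $\log|h'|$. In view
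of~\eqref{eq:weight}, it follows that $u$ is $\Gamma$-invariant. It also
follows that $u$ tends to $0$ at each point $x\in\D\cap\rP^1$. Indeed, near
$x$ the function $\log|W|$ is continuous up to a multiple of $\log|\zeta-x|$
(of $\log|\zeta|$ if $x=\infty$), and the nonreal points of $\tR$ and $Q$ do
not accumulate at $x$. Thus $u$ descends to a continuous function on $\C$
which is harmonic off $\C_\si$ and vanishes on $\C_\si$. Hence $u=0$, which
proves~\eqref{eq:jensen}.

\smallskip
\emph{Step 4: passing to the limit.} Let $\delta(x)$ be the spherical distance
from $x\in\rP^1$ to $Q$. It is bounded away from zero on $\Pi\cap\rP^1$.
Therefore $\delta\ge\mathrm{const}\cdot\|h\|^{-2}$ on $h(\Pi)\cap\rP^1$, and
$\log\delta$ is integrable by~\eqref{eq:beardon}. The sums $\sum_m|c_{m,M}|$
are bounded, so that $F_M^{(j)}(x)=O(\delta(x)^{-j-1})$ for $1\le j\le n$
uniformly in $M$. Hence the functions $\log|W_M|$ have a common integrable
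majorant on $\rP^1$. They converge to $\log|W|$ almost everywhere, and Fatou's
lemma gives
$$
\limsup\int\log|W_M|\,d\om_\zeta\le\int\log|W|\,d\om_\zeta.
$$
Fix points $\zeta_+,\zeta_-$ outside $\tR$ and $Q$, one in each half-plane,
and put $G(p)=G(\zeta_+,p)+G(\zeta_-,p)$. Comparing~\eqref{eq:jensen} with the
usual Poisson--Jensen formula for the rational function $W_M$, we get
\begin{equation}\label{eq:mass}
\limsup\sum_{p\in R_M}G(p)\le\sum_{p\in\tR}G(p).
\end{equation}

Fix a compact neighborhood $K_0\subset\D\setminus\infty$ of $\tI$. Outside
$K_0$ one has $\om(p,\tI)\le cG(p)$ for some constant $c$, since
$\om(p,\tI)$ is at most, and $G(p)$ is at least, a positive multiple of
$|\im p|/(1+|p|^2)$. Given $\eps>0$, choose a compact set $K$ with
$K_0\subset K\subset\D\setminus\infty$ such that $\partial K$ avoids $\tR$ and
$\sum_{p\in\tR\setminus K}G(p)<\eps$. On $K$ the divisors $R_M$ converge to
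$\tR$. So~\eqref{eq:mass} implies
$\limsup\sum_{p\in R_M\setminus K}G(p)\le\eps$. Using the upper semicontinuity
of $\om(\,\cdot\,,\tI)$ on $K$, we obtain
$$
\limsup\Om_{\gamma_M}(\tI)\le\sum_{p\in\tR}\om(p,\tI)+c\eps.
$$
Together with~\eqref{eq:lift}, this proves~(2).
\end{proof}

We now turn to rational curves. Let $\Pol$ be the space of complex polynomials
of degree at most $d$, regarded as sections of $\mathcal O(d)$ on $\cP^1$, and
let $\Gr$ be the Grassmannian of its $(n+1)$-dimensional subspaces. Its
dimension is $N=(n+1)(d-n)$. The Wronskian of $V\in\Gr$ defines a divisor
$R(V)$ of degree $N$ on $\cP^1$. Base points of $V$ are allowed. The following
statement is proved in \S\ref{sc:wr}.

\begin{theorem}\label{th:rational}
Let $V\in\Gr$ and $k\ge1$. If a nonzero $y\in V$ vanishes on an effective
divisor $A$ of degree $n+k$ supported on an arc $I\subset\rP^1$, then
$\sum_{p\in R(V)}\om(p,I)\ge k$.
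\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:rolle}]
For $g=0$ this is Theorem~\ref{th:rational}. For $g\ge1$ apply
Proposition~\ref{prop:approx}, taking for $A$ the part of $\gamma^*H$ on $I$.
Then $\gamma_M^*H\ge A$, so that $\deg A\le n+\Om_{\gamma_M}(\tI)$. Now let
$M\to\infty$.
\end{proof}

For the proof of Theorem~\ref{th:angle} we need the formula of Karp and
Purbhoo.

\begin{theorem}[{\cite[Theorem~1.3]{KP}}]\label{th:KP}
Let the Wronskian of $V\in\Gr$ be proportional to $\prod_{j=1}^N(x+z_j)$,
where $z_j\in\CC$. For a partition $\lambda$ put
$$
\beta^\lambda=\sum_{X\subset\{1,\dots,N\},\ |X|=|\lambda|}\
\Bigl(\sum_{\tau\in S_X}\chi^\lambda(\tau)\,\tau\Bigr)\prod_{j\notin X}z_j
\ \in\ \CC[S_N],
$$
where $\chi^\lambda$ is the irreducible character of the symmetric group
$S_X$ labeled by $\lambda$. Then $V$ has a basis $v_0,\dots,v_n$, and the
$\beta^\lambda$ have a common eigenvector in an irreducible representation of
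$S_N$, such that for all $0\le m_0<\dots<m_n\le d$ the minor
$\det\bigl(v_l^{(m_i)}(0)\bigr)$ is the eigenvalue of $\beta^\lambda$ with
$\lambda=(m_n-n,\dots,m_1-1,m_0)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:angle}]
By Theorem~\ref{th:rolle}, $\Delta\ne0$. The estimate for the argument passes
to the limit in Proposition~\ref{prop:approx}, so we may assume that $g=0$.
Shrinking $I$, we may also assume that $t_0$ and $t_n$ are its ends. Choose a
real coordinate $x$ on $\cP^1$ in which $I=[0,\infty]$.

Write the Wronskian as $W(x)=\prod_{j=1}^N(x+z_j)$ and let
$\theta_j=\arg z_j\in(-\pi,\pi)$. Then $\pi\om(-z_j,I)=|\theta_j|$, so that
$\sum|\theta_j|=\pi\Om(I)<\pi$. Hence the sector
$$
S=\Bigl\{r\exp\Bigl(i\sum_js_j\theta_j\Bigr)\ :\ r\ge0,\ 0\le s_j\le1\Bigr\}
$$
is a convex cone. It contains all products $\prod_{j\notin X}z_j$. In a
unitary representation of $S_N$, each element
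$\sum_{\tau\in S_X}\chi^\lambda(\tau)\tau$ acts as a positive multiple of an
orthogonal projector. Taking the scalar product with the eigenvector, we see
that all the minors in Theorem~\ref{th:KP} lie in $S$.

For $0\le x_0<\dots<x_n$ the generalized Vandermonde determinants
$\det(x_i^{m_l})$ are nonnegative. By the Cauchy--Binet formula,
$\det(v_l(x_i))\in S$. The case $\lambda=\varnothing$ shows that the Wronskian
of $v_0,\dots,v_n$ is exactly $W$, so that
$\hat\gamma=W^{-1/(n+1)}(v_0,\dots,v_n)$. Write
$\arg(x+z_j)=\phi_j(x)\theta_j$, where $\phi_j$ is continuous,
$0\le\phi_j\le1$, $\phi_j(0)=1$, and $\phi_j(\infty)=0$. Then
$$
\arg\Delta(x_0,\dots,x_n)=
\sum_j\theta_j\Bigl(s_j-\frac1{n+1}\sum_{i=0}^n\phi_j(x_i)\Bigr)
$$
for some $s_j\in[0,1]$. Put $x_0=0$ and let $x_n\to\infty$. In the limit, each
average of $\phi_j$ lies between $\frac1{n+1}$ and $\frac n{n+1}$. It
therefore differs from any number in $[0,1]$ by at most $\frac n{n+1}$, and
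the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lens}]
Injectivity follows from Theorem~\ref{th:rolle}. The vectors $\hat\gamma(a)$
and $\hat\gamma(b)$ are independent, so
$\Delta(a,x)/\Delta(x,b)=\varphi(f(x))$ for a M\"obius transformation
$\varphi$ taking $f(a)$ to $0$ and $f(b)$ to $\infty$. Apply
Theorem~\ref{th:angle} to the arcs $[a,x]$ and $[x,b]$. Since $x$ is not a
critical point, $\Om([a,x])+\Om([x,b])=\Om(I)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
(1) Take an arc $I$ free of flattening points. Then $\Om(I)=0$, so all the
determinants $\Delta$ are real and nonzero. By Cramer's rule, $\hat\gamma(t)$
has real coordinates in any basis $\hat\gamma(t_0),\dots,\hat\gamma(t_n)$. In
these coordinates the holomorphic maps $\gamma$ and
$\overline{\gamma\circ\si}$ agree on $I$, and hence everywhere.

(2) By Theorem~\ref{th:rolle},
$N=\sum_j k_j\le\sum_{p\in R}\sum_j\om(p,I_j)$. The arcs cannot cover
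$\C_\si$, so the inner sum is at most $1$, with equality only for
$p\in\bigcup I_j$. Thus all flattening points lie on the arcs, and
$\Om(I_j)=k_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
First let $\C=\cP^1$, $I=[0,1]$, and $\gamma_0=(1:x:\dots:x^{n-1}:P(x))$,
where $P$ is a polynomial. The finite flattening points are the zeros of
$P^{(n)}$. If $P$ has degree $n+k$ and $n+k$ distinct zeros in $I$, then
$\Om(I)=k$.

Next, take $P=(x-p)^{n+1}$, where $p=-\eps e^{i\theta}$ and $0<\theta<\pi$,
and let $\eps\to0$. Then $\pi\Om(I)\to\theta$. The $n$-th divided difference
of $P$ is $\sum_i(x_i-p)$, so that
$$
\arg\Delta(x_0,\dots,x_n)=\arg\sum_i(x_i-p)-\frac1{n+1}\sum_i\arg(x_i-p).
$$
For $x_0,\dots,x_{n-1}\in[0,\eps^2]$ and $x_n=1$ this tends to
$-n\theta/(n+1)$. If $n=1$, any function $\varphi\circ f$ as in
Theorem~\ref{th:lens} is a constant multiple of
$$
\frac{x(x-2p)}{(1-x)(1+x-2p)},
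$$
and the oscillation of its argument on $(0,1)$ tends to $\theta$.

On an arbitrary real curve, choose a real meromorphic function $x$ with a
simple zero at a real point $o$. For small $\rho>0$ put
$\gamma=\gamma_0\circ(x/\rho)$, and let $I_\rho$ be the arc near $o$ on which
$0\le x\le\rho$. The restriction of $\gamma$ to $I_\rho$ is a
reparametrization of $\gamma_0|_{[0,1]}$. As $\rho\to0$, the function
$\om(\,\cdot\,,I_\rho)$ tends to $0$ uniformly outside a fixed coordinate disk
about $o$. By the maximum principle in the two halves of this disk, it differs
there from $\om(x/\rho,[0,1])$ by $o(1)$. The flattening points of $\gamma$ in
the disk correspond to the finite flattening points of $\gamma_0$, and their
total number on $\C$ does not depend on $\rho$. Hence
$\Om_\gamma(I_\rho)\to\Om_{\gamma_0}([0,1])$.
\end{proof}

It remains to prove Theorem~\ref{th:rational}. This takes different tools and
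occupies the next section.

\section{Wronski maps}\label{sc:wr}

The plan is to move $N-k$ points of $R(V)$ to $\rP^1\setminus I$ by the
maximum principle, and to show that the other $k$ points are then forced to
lie on $I$.

\subsection{Preliminaries}\label{par:0}

We keep the notation $\Pol$, $\Gr$, $N$, and $R(V)$ of \S\ref{sc:pr}. For
$v\in\Pol$ let $\bar v$ be the polynomial with conjugate coefficients. A
subspace $V$ is \emph{real} if $\bar V=V$.

Let $e_0<\dots<e_n$ be the orders of vanishing at a point $p$ of the nonzero
elements of $V$. The multiplicity of $p$ in $R(V)$ is $\sum_l(e_l-l)$. Each
$e_l$ is upper semicontinuous in $(V,p)$. Hence the orders are constant along
any path of pairs $(V,p)$ on which the multiplicity is constant.

The \emph{Wronski map} $V\mapsto R(V)$ is a finite morphism $\Gr\to\cP^N$. By
the transversality theorem of Mukhin, Tarasov, and Varchenko~\cite{MTV2}, it
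is unramified over each divisor consisting of $N$ distinct real points.

Let $A$ be an effective divisor of degree $n+k\le d$, where $k\ge1$. Denote by
$X(A)\subset\Gr$ the set of all $V$ containing a nonzero element which
vanishes on $A$. This is an irreducible Schubert variety of dimension $N-k$.

\subsection{A vanishing lemma}\label{par:1}

Fix $V\in\Gr$. For a rational function $\psi$ define a functional on $\Pol$ by
$\eta_\psi(v)=\sum_{x\in\CC}\Res_x\psi v\,dz$. For an effective divisor $A$
supported on $\RR$, let $\CN(A)$ be the space of rational functions $\psi$
with poles bounded by $A$ such that $\psi(\infty)=0$ and $\eta_\psi|_V=0$.
Then
\begin{equation}\label{eq:dim}
\dim\CN(A)=\deg A-\dim V/V(-A),
\end{equation}
where $V(-A)$ consists of the elements of $V$ vanishing on $A$.

\begin{lemma}\label{lem:vanish}
For $\alpha=0,\dots,s$ let $A_\alpha$ be an effective divisor supported on
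$\RR$, let $v_\alpha\in V(-A_\alpha)$, and let $\psi_\alpha\in\CN(A_\alpha)$.
Assume that for each $\alpha\ge1$ the divisor $A_\alpha$ is a multiple of a
single point $p_\alpha$, and
\begin{equation}\label{eq:right}
\sum_{x>p_\alpha}\Res_x\psi_0v_\alpha\,dz=0.
\end{equation}
If $\sum_\alpha\bar v_\alpha\otimes\eta_{\psi_\alpha}=0$ in
$\bar V\otimes\Pol^*$, then the $\bar V$-valued function
$\Psi(z)=\sum_\alpha\psi_\alpha(z)\bar v_\alpha$ vanishes identically.
\end{lemma}

\begin{proof}
By the assumption, $\Psi(z)=O(z^{-d-2})$ at infinity. Let $\ev_z\in V^*$ be
the evaluation at $z$, and let $K\subset\RR$ be a segment containing the
supports of all $A_\alpha$. The form $\Psi(z)\otimes\ev_z\,dz$ takes values in
$\bar V\otimes V^*$ and is holomorphic in the simply connected domain
$\cP^1\setminus K$. Let $\Phi$ be its primitive, and put
$Y(z)=\Phi(z)-\Phi(\bar z)$.

Consider the Hermitian form on $\bar V\otimes V^*$ given by
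$$
q\Bigl(\sum_i\bar w_i\otimes\ell_i\Bigr)
=\sum_{i,j}\ell_i(w_j)\,\overline{\ell_j(w_i)}.
$$
It is indefinite, but on decomposable tensors one has
$q(\bar w\otimes\ell)=|\ell(w)|^2\ge0$. Since $Y$ is harmonic,
\begin{equation}\label{eq:laplace}
\partial_z\partial_{\bar z}\,q(Y)
=q\bigl(\Psi(z)\otimes\ev_z\bigr)
+q\bigl(\Psi(\bar z)\otimes\ev_{\bar z}\bigr)\ge0.
\end{equation}
Thus $q(Y)$ is subharmonic in $\cP^1\setminus K$. It vanishes at the real
points of this domain.

We claim that $q(Y(z))\to0$ as $z\to x\in K$. For nonreal $z$ one has
$$
q(Y)=\sum_{\alpha,\beta}u_{\alpha\beta}\,\overline{u_{\beta\alpha}},
\qquad u_{\alpha\beta}(z)=\int_{\bar z}^z\psi_\alpha v_\beta\,dz,
$$
where the path crosses $\RR$ to the right of $K$. Let $\mu_\alpha$ be the
multiplicity of $x$ in $A_\alpha$. Order a given pair of indices so that
$\mu=\mu_\beta-\mu_\alpha\ge0$. If $\mu=0$ and one of the indices is nonzero,
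order them so that $\alpha\ne0$. Then $\psi_\alpha v_\beta$ is holomorphic at
$x$ and vanishes there to order at least $\mu$. Moreover, the sum of its
residues to the right of $x$ is zero:
\begin{itemize}
\item if $\alpha\ne0$, its only possible finite residue is
$\eta_{\psi_\alpha}(v_\beta)=0$;
\item if $\alpha=\beta=0$, it is a polynomial;
\item if $\alpha=0\ne\beta$, then $\mu>0$, so that $x=p_\beta$
and~\eqref{eq:right} applies.
\end{itemize}
So, for $z$ near $x$, the path defining $u_{\alpha\beta}$ can be replaced by
the segment $[\bar z,z]$, and $u_{\alpha\beta}=O(|z-x|^{\mu+1})$. On the other
hand, $\psi_\beta v_\alpha$ has a pole of order at most $\mu$ at $x$, so that
$u_{\beta\alpha}=O(|z-x|^{-\mu})$. This proves the claim.

By the maximum principle $q(Y)\le0$. Since the value $0$ is attained inside
the domain, $q(Y)\equiv0$. Now~\eqref{eq:laplace} shows that
$\sum_\alpha\overline{\psi_\alpha(w)}\,v_\alpha(z)$ vanishes for $w=z$. This
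function is holomorphic in $z$ and antiholomorphic in $w$, so it vanishes
identically. This means that $\Psi=0$.
\end{proof}

Part~(2) of the next lemma is a special case of the secant conjecture,
cf.~\cite[\S1.3.2]{KP}. Part~(3) is what will keep flattening points from
leaving the real line.

\begin{lemma}\label{lem:count}
Let a nonzero $y\in V$ vanish on an effective divisor $A$ of degree $n+k$,
$k\ge1$, supported on an arc $I$. Assume that $R(V)$ has at least $N-k$ points
on $\rP^1\setminus I$. Then
\begin{enumerate}
\item it has exactly $N-k$ points there, and $A$ is the whole divisor of zeros
of $y$ on $I$;
\item $V$ is real;
\item if $A$ is reduced, then no nonzero $v\in V$ vanishes to order at least
$n+2$ at a point of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a real coordinate such that $\infty$ lies neither in $I$ nor in $R(V)$.
Let $(v_0,A_0)=(y,A)$. By~\eqref{eq:dim}, $\dim\CN(A)\ge k$. For each point
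$p$ of $R(V)$ on $\RR\setminus I$ choose a basis $w_0,\dots,w_n$ of $V$ with
orders $e_0<\dots<e_n$ at $p$, and include the pairs $(w_l,e_lp)$ among the
$(v_\alpha,A_\alpha)$. The dimensions $\dim\CN(e_lp)=e_l-l$ add up to the
multiplicity of $p$. Condition~\eqref{eq:right} holds for these pairs, since
the sum is either empty or equal to $\eta_{\psi_0}(w_l)=0$.

The elements $v_\alpha$ attached to one point are linearly independent, so
$\Psi=0$ implies that all $\psi_\alpha=0$. By Lemma~\ref{lem:vanish}, the map
\begin{equation}\label{eq:map}
\bigoplus_\alpha\CN(A_\alpha)\to\bar V\otimes(\Pol/V)^*,\qquad
(\psi_\alpha)\mapsto\sum_\alpha\bar v_\alpha\otimes\eta_{\psi_\alpha},
\end{equation}
is injective. Its target has dimension $N$, and its source has dimension at
least $N$. An additional point of $R(V)$ on $\RR\setminus I$, or a larger
divisor $A$, would give a source of dimension greater than $N$. This
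proves~(1).

It also follows that~\eqref{eq:map} is onto. Since $A_\alpha$ is supported on
$\RR$, the polynomial $\bar v_\alpha$ vanishes on it, and
$\eta_{\psi_\alpha}(\bar v_\alpha)=0$. Thus the contraction
$\bar v\otimes\eta\mapsto\eta(\bar v)$ vanishes on
$\bar V\otimes(\Pol/V)^*$. Hence $\bar V\subset V$, which proves~(2).

Finally, let $A$ be reduced, and let $v\ne0$ vanish to order at least $n+2$ at
$p\in I$. By~(1), $v$ and $y$ are linearly independent. Add the pair
$(v,(n+2)p)$ to our collection. By~\eqref{eq:dim}, this increases the
dimension of the source by at least $2$, whereas~\eqref{eq:right} imposes only
one linear condition on $\psi_0$. By Lemma~\ref{lem:vanish}, a space of
dimension at least $N+1$ embeds into $\bar V\otimes(\Pol/V)^*$, which is
impossible.
\end{proof}

\subsection{The deformation}\label{par:2}

\begin{proposition}\label{prop:inside}
Under the assumptions of Lemma~\ref{lem:count}, let $A$ be reduced. Then the
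remaining $k$ points of $R(V)$ lie on $I$.
\end{proposition}

\begin{proof}
Let $E$ be the part of $R(V)$ on $\rP^1\setminus I$; its degree is $N-k$.
Choose a real coordinate $x$ such that $0\in I$ and $\infty$ lies neither in
$I$ nor in $E$. Put
$$
Z(A,E)=\{V'\in X(A)\ :\ R(V')\ge E\}.
$$
By Lemma~\ref{lem:count}(2), this projective variety has only real points, so
it is finite. It is cut out in the $(N-k)$-dimensional variety $X(A)$ by $N-k$
equations. Therefore each of its points persists under a small perturbation of
$E$. The assertion to be proved is preserved under limits, so we may assume
that $E$ is reduced.

\smallskip
\emph{Step 1: contracting $A$.} Let $a_1,\dots,a_{n+k}$ be the points of $A$,
and let $A_t$ be the divisor of zeros of $P_t(x)=\prod_i(x-ta_i)$. Each
component of the variety
$$
\{(t,V')\in\CC\times\Gr\ :\ V'\in Z(A_t,E)\}
$$
has dimension at least $1$. Take an irreducible curve in this variety through
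$(1,V)$. Since $Z(A,E)$ is finite, $t$ is nonconstant on the curve, and its
normalization is a finite ramified covering of the $t$-line. Lifting the
segment $[0,1]$, we get a continuous path $V_t\in Z(A_t,E)$ with $V_1=V$. By
Lemma~\ref{lem:count}, each $V_t$ is real, and all real points of the divisor
$B_t=R(V_t)-E$ of degree $k$ lie on $I$.

The space $V_0$ contains an element of order at least $n+k$ at $0$, whereas
the multiplicity of $0$ in $R(V_0)$ is at most $k$. Hence $B_0$ is the point
$0$ taken $k$ times, and the orders of $V_0$ at $0$ are
\begin{equation}\label{eq:orders}
0,\ 1,\ \dots,\ n-1,\ n+k.
\end{equation}

For small $t$ the space $V_t$ therefore contains polynomials
$w_{l,t}=x^l+O(x^n)$, $0\le l<n$, with bounded coefficients. It also contains
a nonzero multiple $P_tg_t$ of $P_t$. If we normalize $g_t$ to have norm $1$,
then by~\eqref{eq:orders} none of its limits as $t\to0$ vanishes at $0$. So we
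may assume instead that $g_t(0)=1$ and the $g_t$ are bounded. Then, as
$t\to0$,
$$
t^{-l}w_{l,t}(tx)\to x^l,\qquad t^{-n-k}(P_tg_t)(tx)\to P_1(x).
$$
The Wronskian of the limits is proportional to $P_1^{(n)}$, which has $k$
simple real zeros. Since $V_t$ is real, it follows that for small $t>0$ the
divisor $B_t$ consists of $k$ distinct real points.

\smallskip
\emph{Step 2: the type of a collision.} Identify the reduced divisors of
degree $k$ on $I$ with the points of the convex set
$\Sigma=\{\mathbf p\in I^k: p_1<\dots<p_k\}$. By \S\ref{par:0}, over the
divisors $E+\mathbf p$, $\mathbf p\in\Sigma$, the Wronski map is a trivial
covering. Let $s:\Sigma\to\Gr$ be the sheet containing $V_t$ for small $t>0$.
It extends continuously to the closure $\bar\Sigma$. Indeed, the set of its
limit values at a point of $\bar\Sigma$ is connected, since $\Sigma$ is
convex, and finite, since the Wronski map is finite. One has
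$s(0,\dots,0)=V_0$.

Let a point $p$ occur exactly $\mu\ge1$ times in $\mathbf p\in\bar\Sigma$. We
claim that the orders of $s(\mathbf p)$ at $p$ are $0,\dots,n-1,n+\mu$. First,
move the $k$-fold point from $0$ to $p$. Its multiplicity is constant, so the
orders of $s(p,\dots,p)$ at $p$ are given by~\eqref{eq:orders}. Next, move
along the straight segment from $\mathbf p$ to $(p,\dots,p)$. Before the end
of this segment the multiplicity of $p$ is $\mu$, so the orders at $p$ are
constant. At the end they can only increase. Thus the first $n$ orders of
$s(\mathbf p)$ at $p$ are $0,\dots,n-1$, and the last one is $n+\mu$.

\smallskip
\emph{Step 3: there are no collisions.} Let $t_0\in(0,1]$ be the largest
number such that $B_t\in\Sigma$ for $0<t<t_0$. Then $B_{t_0}\in\bar\Sigma$ and
$V_{t_0}=s(B_{t_0})$. If $B_{t_0}$ had a multiple point, then by Step~2 a
nonzero element of $V_{t_0}$ would vanish there to order at least $n+2$. As
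$A_{t_0}$ is reduced, this contradicts Lemma~\ref{lem:count}(3). Hence
$B_{t_0}\in\Sigma$. Since all $V_t$ are real, the points of $B_t$ remain
simple and real for $t$ near $t_0$, and so they remain on $I$. Therefore
$t_0=1$ and $B_1\in\Sigma$.
\end{proof}

The last step is modeled on the cross theorems for separately analytic
functions, see~\cite{Si}.

\begin{proof}[Proof of Theorem~\ref{th:rational}]
Replacing $y$ in a basis of $V$ by a close polynomial, we can split the
multiple points of $A$ inside $I$. Since $\om(\,\cdot\,,I)$ is upper
semicontinuous, it suffices to treat the case of reduced $A$.

Let $Z\subset(\cP^1)^N$ be the set of all tuples $(p_1,\dots,p_N)$ which list
the points of $R(V')$ for some $V'\in X(A)$. It is the preimage of an
irreducible variety of dimension $N-k$ under the quotient map by $S_N$. So $Z$
is a projective variety of pure dimension $N-k$.

Take a nonzero continuous function $b:\rP^1\to[0,1]$ with compact support
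$S\subset\rP^1\setminus I$, and extend it harmonically to both half-planes.
The extension, still denoted by $b$, is continuous and nonnegative on $\cP^1$
and vanishes on $\rP^1\setminus S$. Hence it is subharmonic off $S$. Among the
points where $u=\sum_ib(p_i)$ attains its maximum on $Z$, choose a point
$\mathbf p$ with the greatest number $j$ of coordinates in $S$.

Suppose that $j<N-k$. Then $Z$ contains an irreducible projective curve
through $\mathbf p$ on which these $j$ coordinates are constant. Let $T$ be
its normalization. Consider the open subset of $T$ where all the other
coordinates lie off $S$, and let $T_0$ be a component of this subset
containing a preimage of $\mathbf p$. The function $u$ is subharmonic on $T_0$
and attains its maximum there, so it is constant on $T_0$. Some coordinate
maps $T$ onto $\cP^1$; hence $T_0\ne T$. A boundary point of $T_0$ gives a
point of maximum with more than $j$ coordinates in $S$, a contradiction.

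Thus $j\ge N-k$. By Proposition~\ref{prop:inside}, $k$ coordinates of
$\mathbf p$ lie on $I$, where $b=0$. Hence $u\le N-k$ at $\mathbf p$, and so
everywhere on $Z$. Now let $b|_{\rP^1}$ increase to the characteristic
function of $\rP^1\setminus I$. In the limit we get
$$
\sum_{p\in R(V)}\bigl(1-\om(p,I)\bigr)\le N-k,
$$
which is the required inequality.
\end{proof}

\section{Remarks and problems}\label{sc:rmk}

\noindent I. Let $\gamma$ have $m\ge1$ nonreal flattening points. The sum of
$\Om(I_j)$ over finitely many disjoint arcs free of flattening points is then
less than $m$. So Theorem~\ref{th:angle} applies to all of these arcs with at
most $m-1$ exceptions. For instance, a function with a single nonreal critical
point is injective on every arc free of critical points. This fails for $m=2$.
Indeed, for $f=x+c/x$ with $c\notin\RR$ and $I=[0,\infty]$ one has
$f(0)=f(\infty)$ and $\Om(I)=1$. This example also shows that equality in
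Theorem~\ref{th:rolle} can hold for a function which cannot be made real.

\medskip
\noindent II. In Theorem~\ref{th:rational}, the number $k$ is the codimension
of the Schubert variety $X(A)$. For other Schubert conditions the codimension
need not be a lower bound for $\Om(I)$. The cubic $(1:x^2:x^3-x)$ identifies
the ends of $I=[-1,1]$, which is a condition of codimension $2$. Its
flattening points are $\infty$ and $\pm i/\sqrt3$, so that $\Om(I)=\frac43$.

\begin{problem}
Find the infimum of $\Om(I)$ over the maps to $\cP^n$ which take a given
number of points of $I$ into a projective subspace of a given codimension
greater than one.
\end{problem}

By Proposition~\ref{prop:approx}, it is enough to solve this problem for
rational curves.

\end{document}
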